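\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ork}{\operatorname{Ork}}
\newcommand{\rmax}{\operatorname{r_{max}}}
\newcommand{\blen}{\operatorname{b\ell}}
\newcommand{\al}{\operatorname{al}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Span}[1]{\left\langle #1\right\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
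\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{The ternary forms of maximum rank in a given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a ternary form of degree $d\ge5$ over an algebraically closed field of characteristic zero. We prove that the Waring rank of $f$ is at most $\lfloor(d+1)^2/4\rfloor$ unless the curve $f=0$ has a point of multiplicity $d-1$, and we list all the forms that exceed this bound. They exceed it by one, so they are exactly the forms of maximum rank. Their locus is irreducible, of dimension $2d+2$ for even $d$ and $2d$ for odd $d$. We also show that the maximum rank of a smooth plane curve is $\lfloor(d+1)^2/4\rfloor$, and that the maximum open rank of an essentially ternary form is $\lfloor d^2/4\rfloor+d$.
\end{abstract}

\maketitle

\textbf{Keywords:} Waring problem, maximum rank, open rank, apolarity.

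\medskip
\textbf{MSC2020:} 15A69, 14N07, 14H50, 14H60, 13H10.

\section{Introduction}

The rank of a form of degree $d$ is the least number of $d$th powers of linear forms that add up to it. Let $\rmax(n,d)$ be the largest rank that occurs in $n$ indeterminates, over an algebraically closed field of characteristic zero. One may ask for this number and, more demandingly, for the forms that reach it. For binary forms both answers go back to Sylvester (see \cite{CS}, \cite[Sec.~1.3]{IK}). For ternary cubics and quartics both are in Kleppe's thesis \cite{K}. For quintics the value $\rmax(3,5)=10$ comes from \cite{D2} and \cite{BuT}.

For arbitrary $d$, De Paris proved in \cite{D3} that $\rmax(3,d)\le\lfloor(d^2+6d+1)/4\rfloor$. This improves, in three variables, the general bound of \cite{BlT}, and together with the ranks of monomials \cite{CCG} it gives $\rmax(3,d)=d^2/4+O(d)$. He also proposed $\lfloor(d^2+2d+5)/4\rfloor$ as the exact value. Forms of at least that rank were found in \cite{BuT} for odd $d$ and in \cite{D4} for even $d$, while in \cite{D5} the upper bound is reported as open already for sextics. Much less is known about the forms of maximum rank. Their locus is studied in \cite{BHMT}, where it is shown that for ternary forms each component has dimension at least five.

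In the present paper we find all the ternary forms of maximum rank, in every degree $d\ge5$. Set $k=\lfloor d/2\rfloor$. Consider a form
\[
f=xA(y,z)+B(y,z),\qquad A\ne0,
\]
let $\theta$ be a nonzero constant coefficient operator in $y,z$ of least degree $e$ that annihilates $A$, and let $\kappa=\partial_{\theta^2}B$. We prove in Theorem~\ref{Main} that a ternary form has rank greater than $\lfloor(d+1)^2/4\rfloor$ if and only if, in suitable coordinates, it is as above and
\begin{itemize}
\item[(a)] $d$ is even, $e=k$ and the constant $\kappa$ is nonzero; or
\item[(b)] $d$ is odd, $e=k$ and $\kappa$ is a nonzero linear form at which $\theta$ vanishes; or
\item[(c)] $d$ is even, $e=k-1$ and $\kappa$ is the square of a nonzero linear form at which $\theta$ vanishes.
\end{itemize}
All these forms have rank $\lfloor(d^2+2d+5)/4\rfloor$, so the value proposed in \cite{D3} follows. The example in \cite{D4} is of type (c), but (a) shows that in even degree a \emph{general} curve with a point of multiplicity $d-1$ has maximum rank. We deduce that the maximum rank locus is irreducible, we compute its dimension, and we find the maximum rank of smooth curves. The same tools give the maximum \emph{open} rank of essentially ternary forms, $\lfloor d^2/4\rfloor+d$. The values $5$ for cubics and $8$ for quartics were obtained in \cite{J} and \cite{BD}.

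Let us describe the method in geometric terms. In \cite{D3} the points of a decomposition are arranged along $d$ lines. We place them instead on one integral curve $C$ of degree about $d/2$, apolar to $f$. On $C$ the form defines a rank two vector bundle, and decompositions correspond to line subbundles. This is the dictionary between secant spaces and extensions of Lange and Narasimhan \cite{LN}; for ranks on curves of positive genus see also \cite{BB}. Clifford's theorem then yields a Sylvester-type bound, provided that some subbundle is available to start with. Since $C$ may be singular, that is not automatic. We obtain it from the skew-symmetric duality that underlies the Buchsbaum--Eisenbud structure theorem \cite{BE}. Two situations need more work: forms supported on a short scheme that lies mostly on a line, and the saving of one last summand in even degree. In both we decompose a derivative of $f$, integrate, and are left with a binary form, as in \cite{D3}. The lower bounds follow the argument of \cite{DT}, \cite{BuT} and \cite{D4}.

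\section{Preparation}

We follow the notation of \cite{D3}, in three variables. The field $\K$ is algebraically closed of characteristic zero, and $S^\bullet=\K[\alpha,\beta,\gamma]$ acts on $S_\bullet=\K[x,y,z]$ by differentiation, $p\mapsto\partial_p$. Forms in $S^\bullet$ define curves in $\Ps^2=\Ps S_1$. We use the same letter for a nonzero $v\in S_1$ and for its point. Throughout, $f\in S_d$ is nonzero, $I$ is its apolar ideal, $H_f(j)=\dim S^j/I_j=H_f(d-j)$, and
\[
k:=\lfloor d/2\rfloor,\qquad \rho:=\lfloor(d+1)^2/4\rfloor=\lceil d/2\rceil(k+1).
\]
The derivatives of $f$ of degree $j$ form the space $I_j^\perp$. In particular, $v$ is a base point of $I_j$ if and only if $v^j$ is a derivative of $f$. We write $\al f$ for the dimension of the space of all derivatives of $f$. The \emph{open rank} $\Ork f$ is the least $r$ such that, for each closed $X\subsetneq\Ps^2$, $f$ is a sum of at most $r$ powers of linear forms outside $X$ (see \cite{J}).

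A scheme $Z\subset\Ps^2$ is \emph{apolar} to $f$ if $I_Z\subseteq I$. For finite $Z$ this means that $f$, as a functional on $S^d$, is induced by a functional $\varphi$ on $H^0(\cO_Z(d))$. If $Z$ is also reduced, it means that $f$ is a combination of the $d$th powers of the points of $Z$. We say that $Z$ is \emph{$j$-independent} if its Hilbert function satisfies $H_Z(j)=\deg Z$. In that case $\cI_Z(j+1)$ is globally generated. Every $Z$ is $(\deg Z-1)$-independent.

\begin{defn}
A finite scheme $Z$ \emph{carries} $f$ if $\varphi$ can be chosen to generate the $\cO_Z$-module $H^0(\cO_Z(d))^*$. We call $f$ a \emph{monoid} if $l^2\in I$ for some nonzero $l\in S^1$, that is, if the curve $f=0$ has a point of multiplicity at least $d-1$.
\end{defn}

Every finite apolar scheme contains a scheme that carries $f$. Suppose that $Z$ carries $f$. Then $Z$ is Gorenstein, hence locally a complete intersection, and the residual scheme $Z:h$ carries $\partial_hf$. Moreover $H_f\le H_Z$. Since $\varphi$ gives a perfect pairing on $\cO_Z$, we have $I_j=(I_Z)_j$ whenever $Z$ is $(d-j)$-independent.

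We use Bertini's theorems in the following form. The general member of a linear system of plane curves without fixed components is smooth off the base locus. It is integral unless the system is \emph{composite}, that is, it consists of forms of some degree $j\ge2$ in two coprime forms.

We also need Hopf's lemma: if a bilinear map $U\times V\to W$ between nonzero spaces has no zero divisors, then $\dim W\ge\dim U+\dim V-1$. Let $\mathcal F$ be a torsion-free sheaf of rank one and degree $s\ge-1$ on an integral curve of arithmetic genus $g$. Hopf's lemma gives Clifford's inequality, as for smooth curves: $h^0(\mathcal F)\le s/2+1$ if $h^1(\mathcal F)>0$. So $h^0(\mathcal F)\le\max\{s/2+1,s+1-g\}$ in any case. On an integral plane curve of degree at least four, a line bundle of degree at most two has $h^0\le1$, because a divisor of degree at most two imposes independent conditions on the canonical system.

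\begin{rem}\label{Bin}
Let $\kappa\ne0$ be a binary form of degree $n$, and let $\lambda=\blen\kappa$ be the initial degree of its apolar ideal. That ideal is generated by coprime forms of degrees $\lambda\le n+2-\lambda$ \cite[Theorem~1.44]{IK}. So the roots of a general apolar form of degree $n+2-\lambda$ give a decomposition of $\kappa$, and they avoid any given finite set. If the first generator is squarefree, then $\rk\kappa=\lambda$.
\end{rem}

\begin{rem}\label{Short}
Suppose that a finite scheme $Y$ is not $j$-independent, $j\ge1$. Then either some line meets $Y$ in degree at least $j+2$, or $\deg Y\ge2j+2$, and in the latter case equality forces $Y$ to lie on a conic (cf.~\cite[Lemma~34]{BGI}). Indeed, the first difference $\Delta$ of $H_Y$ has $\Delta(j+1)\ge1$. If $\Delta(j)=\Delta(j+1)=1$, Davis's theorem \cite{Da} gives the line. Otherwise $\Delta(i)\ge2$ for $1\le i\le j$, whence the other assertions.

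Now let $W$ have degree $w>0$, and let $a=a(W)$ be the least integer such that $\cI_W(a)$ is globally generated. Then at least one of the following holds:
\[
w\ge2a;\qquad w=2a-1\text{ and $W$ lies on a conic};\qquad\text{a line meets $W$ in degree $a$}.
\]
This is clear for $a=1$. For $a\ge2$ there is $Y\supset W$ of degree $w+1$ with $(I_Y)_{a-1}=(I_W)_{a-1}$, and we apply the above with $j=a-1$.
\end{rem}

\begin{rem}\label{Gen}
Let $W$ be a local complete intersection with $\cI_W(a)$ globally generated. A general curve $C$ of degree $a$ through $W$ is reduced, and $W$ is a Cartier divisor on it. Moreover, either $C$ is integral or $\cO_C(W)=\cO_C(a)$. Indeed, if $(I_W)_a$ is composite with a pencil $\Span{p,q}$, then the local ring at a common zero of $p,q$ is flat over $\K[p,q]$, so $\cI_W$ needs $\dim(I_W)_a$ generators there. Hence that dimension is two, and $W$ is a complete intersection of two curves of degree $a$.
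\end{rem}

We first deal with monoids. By Bertini's theorem, if $I$ contains a reduced curve of degree $c$ and $I_j$ has no base points, then $\rk f\le cj$. For $B=0$, the next lemma recovers the rank computed in \cite[Theorem~5.1]{DS}.

\begin{lemma}\label{Mon}
Let $d\ge2$ and $f=xA+B$ with $A,B\in\K[y,z]$, $A\ne0$. Let $\theta,\theta'\in\K[\beta,\gamma]$ generate the apolar ideal of $A$, with degrees $e\le e'$, $e+e'=d+1$. Set $\delta=e'-e$ and $\kappa=\partial_{\theta^2}B$, a form of degree $\delta-1$ (zero if $\delta=0$).
\begin{enumerate}
\item If $\kappa$ is a combination of $s$ powers of linear forms in $y,z$ at which $\theta$ does not vanish, then $\rk f\le ee'+s$. In particular, $\rk f\le ee'+\delta$.
\item A decomposition of $f$ with no point on the line $\alpha=0$ has at least $ee'+\al\kappa$ summands.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After subtracting $s$ powers from $B$ we may assume $\kappa=0$. The derivatives of $A$ of degree $e'-1$ are the binary forms of that degree annihilated by $\theta$, so $\partial_\theta B$ is one of them. Also $\partial_{\theta'}B$ is a derivative of $A$, as is every binary form of degree $e-1$. Hence $I$ contains forms $\theta+\alpha q$ and $\theta'+\alpha q'$, which have no common zero with $\alpha^2$. So $I_e$ contains a reduced curve and $I_{e'}$ has no base points, and $\rk f\le ee'$.

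(2) Let $Z$ be the set of points of the decomposition, and let $J$ be the image of $I$ in $\K[\beta,\gamma]$. Since $\alpha$ is not a zero divisor modulo $I_Z$, we have $\deg Z=\dim S^\bullet/(I_Z+(\alpha))\ge\dim\K[\beta,\gamma]/J$. If $q\in J$, then $\partial_qA=0$ and $\partial_qB$ is a derivative of $A$. So $J\subseteq(\theta,\theta')$, and $q\mapsto\partial_{\theta q}B$ is well defined on $(\theta,\theta')/J$. Its image contains all the derivatives of $\kappa$, and $(\theta,\theta')$ has colength $ee'$.
\end{proof}

\begin{rem}\label{Red}
Let $d\ge3$ and let $f$ be apolar to a reduced curve of degree $c\ge2$. Then $\rk f\le cd-1$. If $c=2$ and $f$ is not a monoid, then $\rk f\le2d-2\le\rho$. Indeed, $\rk f\le c(d-1)$ unless $I_{d-1}$ has a base point $v$, say $\partial_\alpha f=v^{d-1}$. If $\alpha(v)\ne0$, then $f$ is a binary form plus a power, and $\rk f\le d+1$. If $\alpha(v)=0$, then $f$ is a monoid with $e=1$, and $\rk f\le2d-1$ by Lemma~\ref{Mon}.
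\end{rem}

Next we look for good apolar curves. Given a point $P$, choose coordinates so that its ideal is $\fp=(\beta,\gamma)$. For $p=\beta p_1+\gamma p_2$ and $q=\beta q_1+\gamma q_2$ in $I\cap\fp$, the form
\[
[p,q]:=p_1q_2-p_2q_1
\]
is well defined modulo $I$. It satisfies $\fp\,[p,q]\subseteq(p,q)$.

\begin{lemma}\label{Br}
Let $d\ge2$, let $P$ be a base point of $I_{k+1}$, and let $a\in\{\lceil d/2\rceil,k+1\}$ be such that $I_a\ne0$. Then $[p,q]\notin I$ for some $p\in I_a$ and $q\in I_{k+1}$.
\end{lemma}
\begin{proof}
The module $T=(I\cap\fp)/\fp I$ is the first Koszul homology of $\beta,\gamma$ on $S^\bullet/I$. This algebra is Gorenstein with socle degree $d$, so the Koszul complex is self-dual. Thus $(p,q)\mapsto\partial_{[p,q]}f$ is a perfect pairing $T_i\times T_{d+2-i}\to\K$, for which multiplication by $\alpha$ is self-adjoint.

The minimal generators of the $\K[\alpha]$-module $I/\fp I$ have the same degrees as those of $I$. This module is the direct sum of $T$ and a free module of rank one. The latter is generated in degree $j$, the least degree of an element of $I$ that does not vanish at $P$.

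First let $a=\lceil d/2\rceil$, so that $d+2-a=k+2$. Decompose $T$ into graded cyclic modules, each of which occupies an interval of degrees. By duality, the intervals that end in degree $\le a$ are as many as those that begin in degree $\ge k+2$. So the rank of $\alpha\colon T_a\to T_{a+1}$ is the number of generators of $T$ of degree $\le a$ minus the number of those of degree $\ge k+2$. Let $\mu$ be the corresponding difference for $I$. The same computation at a point where $I_a$ does not vanish has $j\le a$ and gives rank $\mu-1$. Hence $\mu\ge1$. At $P$ we have $j\ge k+2$, so the rank is $\mu+1>0$. As $T_{a+1}$ is dual to $T_{k+1}$, there are $p\in I_a$ and $q\in I_{k+1}$ with $\partial_{[\alpha p,q]}f\ne0$. In particular $[p,q]\notin I$.

It remains to consider $a=k+1$ for even $d$. If $I_k\ne0$, we take the pair $\alpha p,q$ just found. If $I_k=0$, then $T_{k+1}=I_{k+1}$ is nonzero and dual to itself.
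\end{proof}

\begin{lemma}\label{Int}
For $j\ge2$ we have $I_j\ne\K[\beta,\gamma]_j$. For $d\ge2$, the system $I_{k+1}$ has no fixed components, and its general member is integral.
\end{lemma}
\begin{proof}
If $\fp^j\subseteq I$, then $f$ is carried by a subscheme of the fat point defined by $\fp^j$. That subscheme is proper, because the fat point is not Gorenstein, so it lies on a curve of degree $j-1$. Thus $0\ne\alpha I_{j-1}\subseteq I_j$, which proves the first assertion.

We have $\dim I_{k+1}\ge\binom{k+3}2-\binom{k+2}2=k+2$. At a point of a fixed component all the brackets $[p,q]$ would vanish, against Lemma~\ref{Br}. A composite system of degree $k+1$ and of that dimension would be $\K[\beta,\gamma]_{k+1}$ in suitable coordinates.
\end{proof}

Let $C\colon p=0$ be a reduced curve of degree $a\le d$, apolar to $f$. Let $g=\binom{a-1}2$ and $\omega=\cO_C(a-3)$. By Serre duality, $f\in H^0(\cO_C(d))^*=\Ext^1(\cO_C,\omega(-d))$ defines an extension
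\[
0\longrightarrow\cO_C(a-d-3)\longrightarrow E\overset{\pi}{\longrightarrow}\cO_C\longrightarrow0 .
\]
Let $Z\subset C$ be finite, with ideal $M\subseteq\cO_C$. We have $\Ext^1(M,\omega(-d))=H^0(M(d))^*$ and $\Ext^1(\cO_Z,\omega(-d))=H^0(\cO_Z(d))^*$. So the inclusion of $M$ lifts to $E$ if and only if $Z$ is apolar to $f$, and the lifts correspond to the functionals $\varphi$ on $Z$ that induce $f$. A lift is saturated if and only if $\varphi$ is a generator. In particular, a Cartier divisor $W$ of degree $w$ that carries $f$ gives a line subbundle $\cO_C(-W)\subset E$, with quotient $\cO_C(W)(a-d-3)$. We set
\[
\cN_W:=\cO_C(2W)(a-d-3),\qquad\deg\cN_W=2w-a(d+3-a).
\]
Conversely, if $C$ is integral, each saturated subsheaf of $E$ of rank one, other than $\Ker\pi$, is the ideal of a scheme that carries $f$. Finally, $\pi$ identifies $H^0(E(j))$ with $I_j/(p)_j$ for $j<d+3-a$.

\begin{rem}\label{NoZero}
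Let $a\in\{\lceil d/2\rceil,k+1\}$, and suppose that the general member $C$ of $I_a$ is integral. Then the sections of $E(k+1)$ have no common zero on $C$. Indeed, a common zero $P$ would be one of the finitely many base points of $I_{k+1}$. If the section $q$ vanishes at $P$, then the ideal $q\fm_P^{-1}\subseteq\cO_C$ lifts to $E$. It contains $[p,q]$, so $[p,q]\in I$. For general $p$ and $q$ this contradicts Lemma~\ref{Br}.

A general section therefore vanishes only at smooth points, and its saturation is a line subbundle. So $f$ is carried by a Cartier divisor on $C$ of degree at most $a(k+1)$.
\end{rem}

\begin{rem}\label{Hyp}
Let $V$ be a nonzero space of sections of a rank two bundle on an integral curve, with no common zero in the singular locus. Suppose that no hyperplane of $V$ lies in a subsheaf of rank one. Then, for a general point $v$, the sections that vanish at $v$ form a nonzero subspace of codimension two, again with no common zero in the singular locus. Otherwise, a fixed nonzero functional on $V$, which factors through the fibre at a singular point, would factor through the fibre at a general $v$ too. Its kernel would then lie in a subsheaf of rank one.
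\end{rem}

The next two lemmas turn a Cartier divisor into a decomposition.

\begin{lemma}\label{Link}
Let $W$ be a Cartier divisor of degree $w$ that carries $f$, on a reduced apolar curve $C$ of degree $a$.
\begin{enumerate}
\item If $\cN_W^{-1}$ is globally generated and $H^1(\cN_W^{-1})=0$, then $f$ has a decomposition on $C$ with at most $a(d+3-a)-w$ summands, avoiding any given finite set.
\item The hypothesis of (1) holds if $a\ge2$, $a(d+6-2a)\ge2w+2$, and either $C$ is integral or $\cO_C(W)=\cO_C(j)$ for some $j$.
\item Let $C$ be smooth, and let $T$ be an effective divisor disjoint from $W$ with $H^1(\cN_W^{-1}(T))=0$. If $\cN_W^{-1}(T)$ has no multiple base point outside $W$, then $\rk f\le a(d+3-a)-w+\deg T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=E/\cO_C(-W)$, and take $T=0$ for (1). The obstruction to lifting the inclusion $Q(-T)\to Q$ to $E$ lies in $H^1(\cN_W^{-1}(T))=0$. The composition of a lift with $\pi$ is a section of $Q^{-1}(T)$ that vanishes at no point of $W$. We can change it by the product of the equation of $W$ with any section of $\cN_W^{-1}(T)$. By Bertini's theorem, its divisor is reduced for a general lift, and in case (1) it avoids any given finite set. This divisor is apolar to $f$ and has degree $a(d+3-a)-w+\deg T$.

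The inequality in (2) says that $\deg\cN_W^{-1}\ge2g$, which suffices on an integral curve. In the other case it gives $\cN_W^{-1}=\cO_C(m)$ with $m\ge a-2\ge0$.
\end{proof}

\begin{lemma}\label{Smooth}
Let $W$ be a Cartier divisor of degree $w$ that carries $f$, on an integral apolar curve $C$ of degree $a$. Let $\Sigma\subset C$ be finite, and let $r$ be an integer with
\[
r\ge\max\{\,w,\ a(d+3-a)-w,\ ad/2+1\,\}.
\]
Then, for some $b\ge0$, there is an irreducible family of divisors of degree $r-b$ that carry $f$, whose general member $Z$ is reduced and avoids $\Sigma$ and the singular points. Moreover $s:=\deg\cN_Z\ge0$, $h^1(\cN_Z)\ge b$, and the dimension $\nu$ of the corresponding family of subbundles satisfies
\[
h^0(\cN_Z)\ge\nu\ge s/2+r-ad/2 .
\]
In particular, $\rk f\le r$.
\end{lemma}
\begin{proof}
We first reduce to the case $\deg\cN_W\ge0$. Suppose that $\deg\cN_W<0$, and let $T$ be a general effective divisor of degree $t=h^1(\cN_W^{-1})$. Then $H^1(\cN_W^{-1}(T))=0$, and as in the previous proof $Q(-T)\to Q$ lifts to $E$. The saturation of the lift is a line subbundle $Q(-T')$ with $0\le T'\le T$, and it is not $\Ker\pi$. So $f$ is carried by a Cartier divisor $W_1$ of degree $a(d+3-a)-w+\deg T'$, and $\deg\cN_{W_1}>0$. If $t>0$, Clifford's inequality for $\omega\otimes\cN_W$ gives $a(d+3-a)-w+t\le ad/2+1$. In any case $\deg W_1\le r$, and we replace $W$ by $W_1$.

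Let $T_0$ consist of $r-w$ general points, and let $M=\cO_C(-W-T_0)\subset E$. By \cite[Proposition~2.2.8]{HL}, the Quot scheme of $E$ has an irreducible component through $M$ of dimension at least
\[
\hom(M,E/M)-\operatorname{ext}^1(M,E/M)=\chi(M^{-1}\otimes E/M)=2r-ad+g-1.
\]
At a point of it near $M$, the inclusion into $E$ vanishes only simply, at $b\le r-w$ smooth points. So its saturation is a subbundle $\cO_C(-Z)$, where $\deg Z=r-b\ge w$. For the general value of $b$, these subbundles form an irreducible family of dimension $\nu\ge2r-ad+g-1-b$. Since $s=2(r-b)-ad+2g-2\ge0$, we obtain
\[
\nu\ge s/2+r-ad/2\ge s/2+1,\qquad\nu\ge s+1-g+b .
\]
The tangent space to the family at a general member is a subspace of $H^0(\cN_Z)$ of dimension $\nu$. By Riemann--Roch, $h^1(\cN_Z)\ge b$.

At a point $P\in Z$, the map $\pi$ identifies the fibres of $E/\cO_C(-Z)$ and $\cO_C$. So the value at $P$ of a tangent vector is the derivative, along the family, of the equation of $Z$, evaluated at $P$. This value is zero if $P$ is a fixed point of the family. It is also zero if $P$ is a smooth point of $C$ and a multiple point of the general $Z$. In either case
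\[
\nu\le h^0(\fm_P\cN_Z)\le\max\{(s+1)/2,\ s-g\},
\]
contrary to the above inequalities.
\end{proof}

We close the section by providing a divisor to start with.

\begin{lemma}\label{Start}
Let $d\ge4$ and $a=k+1$. On a general member $C$ of $I_a$, the form $f$ is carried by a Cartier divisor of degree at most $a^2-1$. If $d$ is odd and $H_f(k)\le2k$, then $f$ is carried by a scheme of degree $H_f(k)$.
\end{lemma}
\begin{proof}
Let $V=H^0(E(a))$, so that $\dim V\ge k+1$. If no hyperplane of $V$ lies in a subsheaf of rank one, Remarks~\ref{NoZero} and~\ref{Hyp} give a section that vanishes at a smooth point and at no singular point. Its saturation gives the required divisor.

Otherwise, a hyperplane of $V$ lies in $H^0(M(a))$, where $M\subset E$ is the ideal in $\cO_C$ of a scheme $W$ that carries $f$. Then
\[
H_W(a)\le H_f(a)+1=H_f(d-a)+1\le H_W(a-1)+1,
\]
that is, $h^1(M(a-1))\le h^1(M(a))+1$. Let $M'$ be any torsion-free sheaf of rank one with $h^1(M'(a))>0$. Hopf's lemma, applied to the product of $\Hom(M'(a),\omega)$ with linear forms, gives $h^1(M'(a-1))\ge h^1(M'(a))+2$. Hence $h^1(M(a))=0$ and $h^1(M(a-1))\le1$. If $M'\subset M$ has colength one, then $h^1(M'(a-1))\le2$, so $h^1(M'(a))=0$ as well. Thus $M(a)$ is globally generated, and $\cI_W$ is generated by elements of $I_a$.

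A singular point $P$ of $C$ is a base point of $I_a$, and the general $p$ has the least multiplicity at $P$ among the elements of $I_a$. So $p\notin\fm_P\cI_W$. As $W$ is a local complete intersection, it is Cartier on $C$. Its degree is $H_W(a)\le H_f(d-a)+1\le\binom{a+1}2+1\le a^2-1$.

Now let $d$ be odd, so that $H_f(k)=H_f(a)$. If $V$ lies in a subsheaf of rank one, the above scheme $W$ has degree $H_W(a)=H_f(a)$. If not, by Remark~\ref{NoZero} a general section of $E(a)$ vanishes nowhere. Its cokernel is $\cO_C(a-2)$, so $\dim V\le1+\binom a2$. Hence $H_f(a)=\binom{a+2}2-1-\dim V\ge2a-1=2k+1$.
\end{proof}

\section{The upper bound}

In this section $d\ge5$ and $f$ is \emph{not} a monoid. Our aim is to prove that $\rk f\le\rho$. We begin with forms that have a derivative $\partial_\alpha f$ carried by a short scheme. We denote by $L$ the line $\alpha=0$.

\begin{rem}\label{Lift}
Let $C\colon p=0$ be a reduced curve that does not contain $L$. Let $W'$ be a Cartier divisor on $C$ that carries $\partial_\alpha f$, and set $W=W'+L\cdot C$. Multiplication by $\alpha$ embeds $\cO_{W'}(d-1)$ into $\cO_W(d)$. Extend the functional on $W'$ to $W$, and let $f_0$ be the form induced by the extension. Then $\partial_\alpha f_0=\partial_\alpha f$.

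Suppose that $\partial_pf_1=0$ and $\partial_\alpha f_1=\partial_\alpha f$. Then $f_1-f_0$ is annihilated by $\alpha$ and $p$, so it is induced by a functional on $L\cdot C$. Hence $f_1$ is induced by a functional on $W$ that restricts to the given one on $\cO_{W'}(d-1)$. This functional is a generator at each point of $W'$, because there it does not vanish on the socle.
\end{rem}

\begin{lemma}\label{Along}
Let $\partial_\alpha f$ be carried by a scheme $W'$ of degree $w'$, let $a=a(W')\ge2$, and suppose that $a(d+4-2a)\ge2w'+2$. Suppose also that $I_{t-1}\subseteq(\alpha)$ for some $t>a$. For general $p\in(I_{W'})_a$, the binary form $\kappa=\partial_pf$ is nonzero, $\lambda:=\blen\kappa\ge t-a$, and
\[
\rk f\le a(d+2-a)-w'+(d-a+2-\lambda).
\]
\end{lemma}
\begin{proof}
The form $\kappa$ is annihilated by $\alpha$, and it is nonzero because $p\notin(\alpha)$. If $q\in\K[\beta,\gamma]$ is nonzero and annihilates $\kappa$, then $pq\in I\smallsetminus(\alpha)$. So $a+\lambda\ge t$.

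We apply Remarks~\ref{Gen} and~\ref{Lift} to the curve $C\colon p=0$. The points of $L\cdot C$ outside $W'$ are simple, and we choose $f_0$ with zero coefficients at them. The form $R=f-f_0$ is binary, and $\partial_pR=\kappa$. Let $q$ be a general binary form of degree $j=d-a+2-\lambda$ apolar to $\kappa$. Its roots $v_i$ are simple and lie off $C$, so $R=R'+\sum_{i=1}^jc_iv_i^d$ with $R'$ apolar to $L\cdot C$.

Let $v$ be a point of $L\cdot C$ outside $W'$, and let $p_v$ be the quotient of $p|_L$ by the equation of $v$. The coefficient of $v^d$ in $R'$ vanishes if and only if $q$ annihilates $\partial_{p_v}R$. The latter is a nonzero form of degree $d-a+1$, while the admissible $q$ generate all the binary operators of degree $d-a+1$. So the coefficient is nonzero for general $q$.

Thus $f_1=f_0+R'$ is carried by $W$, which has degree $w'+a$. By Lemma~\ref{Link}(1),(2) we get $\rk f_1\le a(d+2-a)-w'$, and $\rk f\le\rk f_1+j$.
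\end{proof}

\begin{prop}\label{Line}
Suppose that $I_{t-1}\subseteq(\alpha)$ and that $\partial_\alpha f$ is carried by a scheme $W'$ of degree $w'\le\min\{k,t-1\}$. Then $\rk f\le\rho$.
\end{prop}
\begin{proof}
Since $f$ is not a monoid, $W'\not\subset L$. If $W'$ lies on another line, then $f$ is apolar to a reduced conic and Remark~\ref{Red} applies. So let $W'$ be not collinear, and let $a=a(W')\ge2$. By Remark~\ref{Short} there are three cases.

\emph{Case 1: $w'\ge2a-1$.} As $d\ge2w'$, we have $a(d+4-2a)\ge2(w'+3)$, and Lemma~\ref{Along} applies with $\lambda\ge w'+1-a$. It gives
\[
\rk f\le a(d+2-a)+d+1-2w'\le(a+1)(d-1-a)+4\le\lfloor d^2/4\rfloor+4 .
\]
Since $\rho=\lfloor d^2/4\rfloor+\lceil d/2\rceil$, this suffices for $d\ge7$.

Otherwise $d=6$, $w'=3$, $a=2$, and the lemma gives $\rk f\le12$ as soon as $\lambda=3$. Now $I_2\subseteq(\alpha)$, and no line is apolar to $\partial_\alpha f$. So the quartics $\partial_pf$, $p\in(I_{W'})_2$, form a three-dimensional space $U$. Suppose that its general member $\kappa$ is annihilated by a quadratic form $q_\kappa$. Then $\blen\kappa=2$, and by Terracini's lemma $q_\kappa^2$ lies in the pencil $U^\perp$. A pencil cannot consist of squares, so $q_\kappa$ is constant up to scalars. This gives $\dim U\le2$, a contradiction.

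\emph{Case 2: $w'\le2a-2$ and $Y=W'\cap L$ has degree $a$.} Let $W''=W':\alpha$. Its degree $w''=w'-a$ satisfies $1\le w''\le a-2$. So $\cI_{W''}(a-2)$ is globally generated and, by the residual sequence for $L$, $W'$ is $(a-1)$-independent. Choose $p_0\in(I_{W'})_a$ that restricts to an equation of $Y$ on $L$. For $q\in(I_{W''})_{a-1}$, the form $p=p_0+\alpha q$ lies in $I_{W'}$, and
\[
\partial_pf=\partial_{p_0}f+\partial_q\partial_\alpha f
\]
is a binary form of degree $d-a$. The last summand is apolar to $Y$. It vanishes only for $q\in(I_{W'})_{a-1}$, a subspace of codimension $a$, because $W'$ is $(d-a)$-independent. So it ranges over all the forms of degree $d-a$ apolar to $Y$.

Fix $d+1-2a$ points of $L\smallsetminus Y$. Together with $Y$ they span all the binary forms of degree $d-a$. So we can choose $q$ in such a way that $\partial_pf$ is a combination of their powers. Subtracting from $f$ a combination of their $d$th powers, we get $f_1$ with $\partial_pf_1=0$ and $\partial_\alpha f_1=\partial_\alpha f$.

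These properties are preserved if we add to $p$ a general element of $\alpha^2(I_{W''})_{a-2}$. Then $C\colon p=0$ is reduced, and $p$ is a minimal generator of $\cI_{W'}$ at each point of $W'$: on $L$ because $p|_L$ defines $Y$, and off $L$ by global generation. So $W'=L\cdot C+W''$ as Cartier divisors. By Remark~\ref{Lift}, $f_1$ is carried by $W=2L\cdot C+W''$, and
\[
\cN_W^{-1}=\cO_C(d-1-a)(-2W'').
\]
We have $d-1-a\ge2w''$ and $d-1-a\ge a-2$, because $w'\le k$. So this sheaf is globally generated and has no $H^1$. Lemma~\ref{Link}(1) gives
\[
\rk f\le a(d+3-a)-2a-w''+(d+1-2a)=(a+1)(d-a)+1-w''\le\rho .
\]

\emph{Case 3: $w'\le2a-2$ and a line $l=0$ other than $L$ meets $W'$ in degree $a$.} The scheme $W':l$ has degree $e=w'-a\ge1$, and $w'\ge2e+2$. Let $p$ be the product of $l$ with a general form of degree $e$ through $W':l$. It is squarefree and not divisible by $\alpha$. As in Lemma~\ref{Along}, $\partial_pf$ is a binary form of length at least $t-e-1$. By Remark~\ref{Bin}, after subtracting at most $d+2-t$ powers from $f$ we get a form apolar to $p$. Since $t\ge2e+3$, Remark~\ref{Red} gives $\rk f\le(e+2)d-2e-2$. This is at most $(d^2+2d)/4\le\rho$, because $d\ge2w'\ge4e+4$ and so $(d-2)(d-4e-4)\ge0$.
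\end{proof}

\begin{rem}\label{Small}
The following holds for any form $f$ with $I_1=0$, monoid or not, when $d\ge4$. Let $f$ be carried by a Cartier divisor $W$ of degree $w<2c$, on an integral curve $C$ of degree $c\le k+1$. Then $H^1(\cO_C(c-1)(-W))$ is dual to $H^0(\cO_C(W)(-2))=0$, so $W$ is $k$-independent. Thus $a=a(W)$ satisfies $2\le a\le k+1$, whence $a(d+6-2a)\ge4k+4\ge2w+2$. By Remark~\ref{Gen} and Lemma~\ref{Link}(1),(2), applied to a general curve of degree $a$ through $W$,
\[
\Ork f\le a(d+3-a)-w .
\]
\end{rem}

\begin{prop}\label{Curve}
If the general member of $I_{\lceil d/2\rceil}$ is an integral curve, then $\rk f\le\rho$. In particular, $\rk f\le\rho$ for odd $d$.
\end{prop}
\begin{proof}
Let $c=\lceil d/2\rceil$. By Remark~\ref{NoZero}, $f$ is carried by a Cartier divisor $W$ of degree $w\le\rho$, on an integral curve of degree $c$. If $w\ge2c$, then Lemma~\ref{Smooth} applies with $r=\rho=c(d+1-c)$.

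If $w<2c$, we use Remark~\ref{Small} and the alternatives of Remark~\ref{Short}, with $a=a(W)$. If $w\ge2a$, then $\rk f\le a(d+1-a)\le\rho$. If $W$ lies on a conic, that conic is reduced because $f$ is not a monoid, and Remark~\ref{Red} applies. Otherwise $w\le2a-1$, and a line $\alpha=0$ meets $W$ in degree $a$. Since $d-a+1\ge k$, we have $I_{a-1}=(I_W)_{a-1}\subseteq(\alpha)$. The scheme $W:\alpha$ carries $\partial_\alpha f$ and has degree at most $a-1\le k$. So Proposition~\ref{Line} applies with $t=a$.

The last assertion follows from Lemma~\ref{Int}.
\end{proof}

In even degree $I_k$ may contain no reduced curve. The next two propositions handle the forms with a large Hilbert function.

\begin{prop}\label{Even}
Let $d=2k\ge8$, and suppose that $H_{\partial_\ell f}(k-1)\ge2k+1$ for some $\ell\in S^1$. Then $\rk f\le\rho$.
\end{prop}
\begin{proof}
We write $\ell$ also for the line it defines. By Lemma~\ref{Start}, $\partial_\ell f$ is carried by a Cartier divisor on an integral curve $C\colon p=0$ of degree $k$. The degree of that divisor lies between $2k+1$ and $k^2-1$. So we can apply Lemma~\ref{Smooth} to $\partial_\ell f$, with $r=k^2-1$ and $\Sigma=C\cap\ell$. We get a set $Z$ of $r-b$ points that carries $\partial_\ell f$, with $h^0(\cN_Z)\ge s/2+k/2-1$ and $h^1(\cN_Z)\ge b$.

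If $k\ge5$, Clifford's inequality gives $b=0$. If $k=4$, then $s=6-2b\ge0$. Here $b=2$ is impossible, as it gives a line bundle of degree two with two sections, and $b=1$ forces $\cN_Z=\omega$.

Every decomposition of $\partial_\ell f$ with $n$ points off $\ell$ integrates to an expression
\[
f=v_1^d+\cdots+v_n^d+R,\qquad\partial_\ell R=0 .
\]
Suppose that $\rk f>\rho$. Then always $\rk R>\rho-n$. This excludes $k=4$, $b=3$, since a binary octic has rank at most $8$.

We shall use the following form of Terracini's lemma. In a family of binary forms, let $D_0$ be the apolar divisor of least degree of a general member, and suppose that it is unique. Then the tangent space at that member lies in the span of $D_0+D_1$, where $D_1$ is the reduced divisor of the points of $D_0$ that move. Here the span of a divisor is the space of the forms apolar to it.

\emph{The case $b=0$.} Let $\mathcal Y$ be the variety of all $(v_1,\ldots,v_r)$ with $\ell(v_i)\ne0$ and $\partial_\ell\sum v_i^d=\partial_\ell f$. Let $y_0\in\mathcal Y$ be a point given by $Z$. A form of degree $d-1$ singular along $Z$ is divisible by $p$, as $2r>k(d-1)$. The quotient vanishes on $Z$, so it is zero, as $r>k(k-1)$. Hence the differential of $\partial_\ell\sum v_i^d$ is surjective at $y_0$, and $\mathcal Y$ is smooth there.

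The image of $dR$ at $y_0$ is the intersection of $\sum v_i^{d-1}S_1$ with $\Ker\partial_\ell$. So its annihilator is the restriction to $\ell$ of the space $\Lambda\subseteq S^d$ of the forms singular along $Z$.

On $\mathcal Y$ we have $\rk R\ge k+2$. By Remark~\ref{Bin}, $D_0$ is nonreduced of degree at most $k$. So, at a general point, the image of $dR$ lies in the span of some divisor $D$ of degree $2k-1$. This is a closed condition on the smooth locus of $\mathcal Y$, so it holds at $y_0$. That is, $\Lambda|_\ell$ contains a pencil with a base divisor $D$ of degree $2k-1$.

The multiples of $p$ in $\Lambda$ form $p\,(I_Z)_k$. This subspace has codimension at most one, because $\cO_C(d)(-2Z)$ has degree two. Also $\dim(I_Z)_k\le2$, because $\cO_C(k)(-Z)$ has degree one.

If $(I_Z)_k=\Span p$, then $\Lambda=\Span{p^2,q}$ with $q\notin(p)$. We get $D\le2\,C\cdot\ell$, hence $D\ge C\cdot\ell$. So $q$ vanishes on $2Z+C\cdot\ell$, whose degree exceeds $kd$, a contradiction.

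If $(I_Z)_k=\Span{p,p'}$, then $\Lambda=\Span{p^2,pp',p'^2}$. The restrictions of $p,p'$ to $\ell$ have a common factor of degree at most one. So every pencil in $\Lambda|_\ell$ has a base divisor of degree at most $k+1<2k-1$, again a contradiction.

\emph{The case $k=4$, $b=1$.} Now we let $Z$ move on $C$. Its family has dimension $3=h^0(\cN_Z)$, so it is smooth, with the whole of $H^0(\cN_Z)$ as its tangent space. The form $\partial_pR=\partial_pf$ is constant, so the image $\Theta$ of $dR$ lies in the span of $C\cdot\ell$. As before, the annihilator of $\Theta$ in the dual of that span is the restriction of $H^0(\cO_C(8)(-2Z))$ to $C\cdot\ell$. Since $\cN_Z=\omega$, we have $\cO_C(8)(-2Z)\cong\cO_C(1)$. A nonzero linear form on $\ell$ does not vanish on a divisor of degree three. So $\Theta$ does not lie in the span of a proper subdivisor of $C\cdot\ell$.

On the other hand $\rk R\ge7$, so $D_0$ is nonreduced of degree at most $3$, and $\deg(D_0+D_1)\le5$. Divisors on $\ell$ of degree at most $9$ are $8$-independent. So the spans of $C\cdot\ell$ and $D_0+D_1$ meet in the span of their common part, and therefore $C\cdot\ell\le D_0+D_1$. The moving points are not on $C$, so $C\cdot\ell\le D_0$. This is impossible, as $C\cdot\ell$ has degree $4$.
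\end{proof}

\begin{prop}\label{Six}
If $d=6$ and $H_f(3)\ge9$, then $\rk f\le12$.
\end{prop}
\begin{proof}
Take a general $\ell\in S^1$ and a general cubic $p$ apolar to $\partial_\ell f$. By Lemma~\ref{Int}, $C\colon p=0$ is integral. The form $\partial_pf$ is general among the binary cubics on $\ell$ annihilated by $I_3$, and $\dim I_3\le1$. So $\partial_pf=c_1v_1^3+c_2v_2^3$, where $c_1c_2\ne0$ and $v_1,v_2$ are general points.

We claim that $p(v_i)\ne0$. If $I_3=\Span{p_0}$, this is because we can add multiples of $p_0$ to $p$. If $I_3=0$, define $p_v$ by $\partial_{p_v}f=v^3$. Then $p=c_1p_{v_1}+c_2p_{v_2}$ with general $c_1,c_2$, and $p_{v_2}(v_1)=p_{v_1}(v_2)\ne0$, whence the claim.

Thus some $f_1=f-c_1'v_1^6-c_2'v_2^6$, with $c_1'c_2'\ne0$, is apolar to $C$. A cubic $q$ apolar to $f_1$ has $\partial_qf\in\Span{v_1^3,v_2^3}$. So it lies in $\Span{p,p_0}$, or in $\Span{p,p_{v_2}}$, respectively. Neither $p_0$ nor $p_{v_2}$ annihilates $f_1$. Hence $p$ is the only apolar cubic, and $H_{f_1}(3)=9$.

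Let $E$ be the bundle of $f_1$ on $C$. Its subsheaves of rank one have degree at most $-9$. So a subsheaf of rank one of $E(4)$ has at most three independent sections, and one of $E(4)(-v)$, for a smooth point $v$, has at most two. Since $h^0(E(4))\ge6$, Remark~\ref{NoZero} and two applications of Remark~\ref{Hyp} give a section of $E(4)$ that vanishes at two smooth points and at no singular point. So $f_1$ is carried by a Cartier divisor of degree $9$ or $10$. By Lemma~\ref{Smooth}, $\rk f_1\le10$.
\end{proof}

\begin{prop}\label{Bound}
If $d\ge5$ and $f$ is not a monoid, then $\rk f\le\lfloor(d+1)^2/4\rfloor$.
\end{prop}
\begin{proof}
By Proposition~\ref{Curve} we may assume $d=2k$, $k\ge3$.

Suppose first that $H_f(k)\ge2k+3$. For $k=3$ we use Proposition~\ref{Six}. For $k\ge4$, enlarge $I_k$ to a space $U$ of codimension
\[
2k+3=\tbinom{k+1}k+\tbinom k{k-1}+\tbinom{k-2}{k-2}+\tbinom{k-3}{k-3}.
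\]
By Green's restriction theorem \cite{G}, the restriction of $U$ to a general line $\ell$ has codimension at most $\binom kk+\binom{k-1}{k-1}=2$. So $\{q\in S^{k-1}:\ell q\in U\}$ has codimension at least $2k+1$. It contains the forms of degree $k-1$ apolar to $\partial_\ell f$, and Proposition~\ref{Even} applies.

From now on $H_f(k)\le2k+2$. Let $h$ be the greatest common divisor of $I_k$, and $m$ its degree. Then
\[
H_f(k)=\dim\bigl(S^\bullet/(h)\bigr)_k+H_{\partial_hf}(k-m).
\]
For $m\ge3$ the first summand is at least $3k>2k+2$. So $m\le2$.

\emph{The case $m=0$.} By Proposition~\ref{Curve} we may assume that $I_k$ is composite. Since $\binom k2-1\le\dim I_k\le k+1$, we get $k\le4$ and $I_k\subseteq\K[\beta,\gamma]$ in suitable coordinates. For $k=4$ this gives $I_4=\K[\beta,\gamma]_4$, which Lemma~\ref{Int} excludes.

So $k=3$, and $I$ contains two coprime cubics in $\beta,\gamma$. Then $\fp^5\subseteq I$, and $f=x^2f_4+x^3f_3+\cdots$ with $f_i\in\K[y,z]_i$. If $f_4=0$, then $f$ is carried by a local Gorenstein scheme with $\fm^4=0$. Its degree is at most $6$, because $\dim\fm^2\le\dim(0:\fm^2)=\dim\cO/\fm^2\le3$. Then $\dim I_3\ge4$, again against Lemma~\ref{Int}.

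Hence $f_4\ne0$, and the two cubics generate its apolar ideal in $\K[\beta,\gamma]$. Suppose that $\partial_qf=x^4$, with $q=q_0\alpha^2+q_1\alpha+q_2$ and $q_i\in\K[\beta,\gamma]_i$. The coefficients of $1,x,x^2$ successively give $q_0=q_1=q_2=0$, which is absurd. So $I_4$ has no base points. As $I_3$ contains a reduced curve, $\rk f\le12$.

\emph{The case $m=1$.} Let $h=\alpha$. We have $H_{\partial_\alpha f}(k-1)\le k+1\le2(k-1)$. By Lemma~\ref{Start}, $\partial_\alpha f$ is carried by a scheme $W'$ of degree $w'=H_{\partial_\alpha f}(k-1)$. So $I_k=\alpha\,(I_{W'})_{k-1}$, and $(I_{W'})_{k-1}$ has no common factor. If $w'\le k$, Proposition~\ref{Line} applies with $t=k+1$.

Let $w'=k+1$. If $k=3$, then $W'$ is a complete intersection of two conics, and Lemma~\ref{Along} with $a=2$, $t=4$ gives $\rk f\le12$. If $k\ge4$, no line meets $W'$ in degree $k$ or more, so $W'$ is $(k-2)$-independent by Remark~\ref{Short}. For general $\ell$, the forms of degree $k-1$ apolar to $\partial_\ell f$ are those in $\alpha\,(I_{W'})_{k-2}$. So $H_{\partial_\ell f}(k-1)=2k+1$, and Proposition~\ref{Even} applies.

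\emph{The case $m=2$.} Now $H_{\partial_hf}(k-2)\le1$. If $\partial_hf=0$, we use Remark~\ref{Red}. Otherwise $\partial_hf=v^{d-2}$ for some $v$, and $H_f(k)=2k+2$.

We claim that the general member $C\colon p=0$ of $I_{k+1}$ is smooth. Suppose that $\partial_qf=u^ku'$ with $u,u'\in S_1$ nonzero, and that some line $l$ through $u$ and $u'$ does not divide $h$. Then $lq\in I_k$, so $h$ divides $q$, and $u^ku'$ is a multiple of $v^{k+1}$. Taking $u'=u$ shows that $v$ is the only possible base point of $I_{k+1}$. Taking $u=v$ and $u'$ general shows that not all the members are singular at $v$. This proves the claim.

We have $v\in C$, and $f$ is apolar to the divisor $h\cdot C+v$, but not to $h\cdot C$. So $f$ is carried by a divisor $W$ of degree at least $2k+2$, and one of the following holds.

(i) $W=h\cdot C+v-u$ for a point $u\ne v$. Then $\cN_W^{-1}=\omega(2u-2v)$ has no $H^1$. It has no multiple base point $u'$, since that would give $h^0(2v-2u+2u')=2$. Lemma~\ref{Link}(3) with $T=0$ gives $\rk f\le(k+1)(k+2)-(2k+2)=\rho$.

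(ii) $W=h\cdot C+v$. Then $\cN_W^{-1}=\omega(-2v)$ has $h^1=1$. We take for $T$ a general point. Lemma~\ref{Link}(3) gives $\rk f\le(k+1)(k+2)-(2k+3)+1=\rho$, provided that $\omega(-2v)$ has no multiple base point $u$ outside $W$.

For such a point, $2v+2u$ would impose only two conditions on the curves of degree $k-2$. So $k=3$, and the tangent line to $C$ at $v$ cuts $2v+2u$. We may replace $p$ by $p+c\,hl^2$, where $l$ is a general line through $v$ and $c\in\K$ is general. This does not change the tangent line. On that line, it adds a general multiple of $h$ to the quadratic form that defines the residual intersection. By Bertini's theorem, a double root of the result is a zero of $h$. So $u\in W$, as required.
\end{proof}

\section{The forms of maximum rank}

\begin{thm}\label{Main}
Let $d\ge5$. Every ternary form $f$ of degree $d$ has rank at most $\rho+1=\lfloor(d^2+2d+5)/4\rfloor$. Equality holds if and only if, in suitable coordinates, $f=xA(y,z)+B(y,z)$ with $A\ne0$ and, in the notation of Lemma~\ref{Mon}, one of the following holds:
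\begin{itemize}
\item[(a)] $d=2k$, $e=k$ and $\kappa\ne0$;
\item[(b)] $d=2k+1$, $e=k$ and $\kappa=v$, with $v\ne0$ and $\theta(v)=0$;
\item[(c)] $d=2k$, $e=k-1$ and $\kappa=v^2$, with $v\ne0$ and $\theta(v)=0$.
\end{itemize}
In particular, $\rmax(3,d)=\lfloor(d^2+2d+5)/4\rfloor$.
\end{thm}
\begin{proof}
By Proposition~\ref{Bound} we only have to consider monoids $f=xA+B$. If $A=0$, then $\rk f\le d\le\rho$. Otherwise Lemma~\ref{Mon}(1) gives
\[
\rk f\le ee'+\delta=\frac{(d+1)^2}4+1-\frac{(\delta-2)^2}4 .
\]
This number is $\rho+1$ for $\delta\in\{1,2,3\}$, and it is at most $\rho$ for the other values of $\delta$.

The values $\delta=1,2,3$ correspond to the conditions on $d$ and $e$ in (a), (b), (c). If the condition on $\kappa$ fails, then $\kappa$ is a combination of at most $\delta-1$ powers of linear forms at which $\theta$ does not vanish. (For a quadratic form of rank two, use Remark~\ref{Bin}.) So $\rk f\le\rho$ by Lemma~\ref{Mon}(1).

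Conversely, suppose that (a), (b) or (c) holds. Take any decomposition of $f$, and let $s$ be the number of its points on the line $\alpha=0$. Subtracting those summands does not change $A$. It replaces $\kappa$ by a form $\kappa_1$, where $\kappa-\kappa_1$ is a combination of at most $s$ powers of linear forms at which $\theta$ does not vanish. By Lemma~\ref{Mon}(2), the decomposition has at least $s+ee'+\al\kappa_1$ summands.

If $\kappa_1\ne0$, then $\al\kappa_1\ge\delta$. If $\kappa_1=0$, then $s\ge\delta$. This is clear in case (a). In the other cases it holds because $\theta(v)=0$, and the $(\delta-1)$th powers of $\delta$ distinct points of a line are independent. Hence $\rk f\ge ee'+\delta=\rho+1$.

Each of the three types occurs, because $B\mapsto\partial_{\theta^2}B$ is surjective.
\end{proof}

\begin{prop}\label{Locus}
For $d\ge5$, the closure in $\Ps S_d$ of the set of ternary forms of maximum rank is irreducible. For even $d$ it is the variety of monoids, of dimension $2d+2$. For odd $d$ it has dimension $2d$.
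\end{prop}
\begin{proof}
Let $d$ be even. All the forms of maximum rank are monoids, and a general monoid is of type (a). Monoids depend on the choice of $\Span\alpha$ and of the pair $A,B$, that is, on $2+(2d+1)$ parameters.

Let $d$ be odd. The forms of type (b) are parametrized by an open subset of the irreducible variety of the following data: $\Span\alpha$; a divisor $\theta$ of degree $k$ with a marked root $v$; a form $A$ annihilated by $\theta$; a form $B$ with $\partial_{\theta^2}B\in\Span v$. These give $2+k+k+(2k+1)=2d+1$ parameters.

In both cases, for a general member $A$ is annihilated by the square of no nonzero linear form in $\beta,\gamma$. So $f$ determines $\Span\alpha$, and the parametrizations are generically finite. Passing to $\Ps S_d$ lowers the dimensions by one.
\end{proof}

The bound in Proposition~\ref{Bound} is sharp, even for smooth curves.

\begin{prop}
For $d\ge5$, the maximum rank of a form that defines a smooth plane curve of degree $d$ is $\lfloor(d+1)^2/4\rfloor$.
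\end{prop}
\begin{proof}
Such a form is not a monoid, so Proposition~\ref{Bound} gives one inequality. For a general $f$ of maximum rank, $A$ is squarefree, and hence so is $f$. Let the line $v=0$ be transversal to the curve $f=0$. By Bertini's theorem, $f+cv^d$ defines a smooth curve for general $c\in\K$. Its rank is at least $\rk f-1=\rho$.
\end{proof}

Finally, we determine what the maximum becomes when the points must avoid an arbitrary curve.

\begin{prop}
For $d\ge4$, the maximum open rank of the forms of degree $d$ that essentially depend on three variables is $\lfloor d^2/4\rfloor+d$.
\end{prop}
\begin{proof}
Set $\tau=\lfloor d^2/4\rfloor+d=\lfloor(d+2)^2/4\rfloor-1$ and $c=k+1$. Let $I_1=0$, and let $X\subsetneq\Ps^2$ be closed. By Lemmas~\ref{Int} and~\ref{Start}, $f$ is carried by a Cartier divisor $W$ of degree $w\le c^2-1\le\tau$, on an integral curve $C\not\subseteq X$ of degree $c$. If $w\ge2c$, Lemma~\ref{Smooth} applies with $r=\tau$ and $\Sigma=C\cap X$.

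If $w<2c$, let $a=a(W)$. Since $W$ is not collinear, Remark~\ref{Short} gives $w\ge a+1$. By Remark~\ref{Small}, $\Ork f\le a(d+2-a)-1\le\tau$.

For the opposite inequality take $f=xy^{d-1}+B(y,z)$ with $B$ general. It essentially depends on three variables. Here $e=1$, $e'=d$, and $\kappa=\partial_{\gamma^2}B$ is a general binary form of degree $d-2$, so $\al\kappa=\lfloor d^2/4\rfloor$. By Lemma~\ref{Mon}(2), a decomposition that avoids the line $\alpha=0$ has at least $\tau$ summands.
\end{proof}

\begin{thebibliography}{BHMT}

\bibitem[BB]{BB} E.~Ballico, A.~Bernardi, \emph{On the $X$-rank with respect to linearly normal curves}, arXiv:1002.1578.

\bibitem[BD]{BD} E.~Ballico, A.~De Paris, \emph{Generic power sum decompositions and bounds for the Waring rank}, Discrete Comput. Geom. 57 (2017), 896--914.

\bibitem[BGI]{BGI} A.~Bernardi, A.~Gimigliano, M.~Id\`a, \emph{Computing symmetric rank for symmetric tensors}, J. Symbolic Comput. 46 (2011), 34--53.

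\bibitem[BlT]{BlT} G.~Blekherman, Z.~Teitler, \emph{On maximum, typical and generic ranks}, Math. Ann. 362 (2015), 1021--1031.

\bibitem[BE]{BE} D.~Buchsbaum, D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977), 447--485.

\bibitem[BHMT]{BHMT} J.~Buczy\'nski, K.~Han, M.~Mella, Z.~Teitler, \emph{On the locus of points of high rank}, arXiv:1703.02829.

\bibitem[BuT]{BuT} J.~Buczy\'nski, Z.~Teitler, \emph{Some examples of forms of high rank}, arXiv:1503.08253.

\bibitem[CCG]{CCG} E.~Carlini, M.~V.~Catalisano, A.~V.~Geramita, \emph{The solution to the Waring problem for monomials and the sum of coprime monomials}, J. Algebra 370 (2012), 5--14.

\bibitem[CS]{CS} G.~Comas, M.~Seiguer, \emph{On the rank of a binary form}, Found. Comput. Math. 11 (2011), 65--78.

\bibitem[Da]{Da} E.~D.~Davis, \emph{Complete intersections of codimension 2 in $\mathbb P^r$: the Bezout--Jacobi--Segre theorem revisited}, Rend. Sem. Mat. Univ. Politec. Torino 43 (1985), 333--353.

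\bibitem[D2]{D2} A.~De Paris, \emph{Every ternary quintic is a sum of ten fifth powers}, arXiv:1409.7643.

\bibitem[D3]{D3} A.~De Paris, \emph{The asymptotic leading term for maximum rank of ternary forms of a given degree}, Linear Algebra Appl. 500 (2016), 15--29.

\bibitem[D4]{D4} A.~De Paris, \emph{High-rank ternary forms of even degree}, arXiv:1706.04604.

\bibitem[D5]{D5} A.~De Paris, \emph{Structures of the length seven power sum decompositions of ternary quartics}, arXiv:2309.01414.

\bibitem[DT]{DT} H.~Derksen, Z.~Teitler, \emph{Lower bound for ranks of invariant forms}, J. Pure Appl. Algebra 219 (2015), 5429--5441.

\bibitem[DS]{DS} A.~Dimca, G.~Sticlaru, \emph{Waring rank of binary forms, harmonic cross-ratio and golden ratio}, arXiv:2002.05617.

\bibitem[G]{G} M.~Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, in: Algebraic curves and projective geometry, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

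\bibitem[HL]{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[IK]{IK} A.~Iarrobino, V.~Kanev, \emph{Power sums, Gorenstein algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem[J]{J} J.~Jelisiejew, \emph{An upper bound for the Waring rank of a form}, arXiv:1305.6957.

\bibitem[K]{K} J.~Kleppe, \emph{Representing a homogenous polynomial as a sum of powers of linear forms}, Cand. Scient. thesis, University of Oslo, 1999.

\bibitem[LN]{LN} H.~Lange, M.~S.~Narasimhan, \emph{Maximal subbundles of rank two vector bundles on curves}, Math. Ann. 266 (1983), 55--72.

\end{thebibliography}

\end{document}
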